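\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{\,{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\haus}{{\mathscr H}}
\newcommand{\Leb}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

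\title[Codimension two without non-collapsing]{The codimension two theorem and volume convergence for possibly collapsed $\RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set of every Gromov--Hausdorff limit of $N$-manifolds with a lower Ricci bound has Hausdorff dimension at most $N-2$. This removes the non-collapsing assumption from a theorem of Cheeger and Colding. More generally, on any $\RCD(K,N)$ space the $k$-th singular stratum has dimension at most $k$ if $k\ge N-2$, and it is rectifiable, with a universal measure bound, if $k>N-2$. Both thresholds are sharp. As an application, Colding's volume convergence theorem extends to spaces of essential dimension larger than $N-2$. The main tool is a packing estimate obtained by superposing powers of gradients of Green functions.
\end{abstract}

\maketitle
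\tableofcontents

\section*{Introduction}

The regularity theory of spaces with Ricci curvature bounded from below began with the work of Cheeger and Colding on limits of smooth manifolds \cite{CC97}. It is now mostly carried out in the larger class of $\RCD(K,N)$ metric measure spaces. Outside a set of zero reference measure the picture is complete. By \cite{MN19,BS20} such a space is rectifiable, and there is an integer $n\le N$, the \textit{essential dimension}, such that almost every point has $\R^n$ as its only tangent cone. The remaining points form the singular set $\cS$. Inside it lie the strata $\cS^k$, $k<n$, of points at which no tangent cone splits a factor $\R^{k+1}$.

What is known about the size of these sets depends heavily on whether the space is collapsed.
\begin{itemize}
\item On non-collapsed limits of $N$-manifolds, $\dim_H\cS^k\le k$ and $\dim_H\cS\le N-2$ \cite{CC97}. Effective versions and rectifiability are in \cite{CN13,CJN21}. For non-collapsed $\RCD$ spaces, which may have a boundary, see \cite{DPG18,ABS19,BNS22}. All these works use that tangent cones are metric cones.
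\item On arbitrary $\RCD(K,N)$ spaces, Bru\`e, Pasqualetto and Semola proved De Giorgi's theorem for sets of finite perimeter \cite{BPS,BPS2}. This describes the space almost everywhere with respect to every perimeter measure, but gives no information on singular sets that are not charged by one.
\item Cheeger and Colding hoped that $\cS$ would have Hausdorff codimension at least one in collapsed limits too \cite[p.~408]{CC97}. Pan and Wei \cite{PW22} disproved this with examples where $N-n$ is large and $\dim_H\cS>n$. Another part of the same expectation, that all regular points have the same dimension, was recently confirmed by Ren \cite{Ren26}.
\end{itemize}

The purpose of this note is to determine which of the classical dimension estimates survive collapse. We work with the set $\Sigma^k\supset\cS^k$ of points where \textit{some} tangent cone fails to split $\R^{k+1}$, so that $\cS=\Sigma^{n-1}$. For every $\RCD(K,N)$ space we prove (Theorems \ref{th:dim} and \ref{th:rect}) that
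\[
\dim_H\Sigma^k\le\max\{k,N-2\},
\]
and that, for integers $k\ge1$ with $k>N-2$,
\[
\Sigma^k\ \text{is $k$-rectifiable}\qquad\text{and}\qquad \haus^k\big(\Sigma^k\cap B_1(p)\big)\le C_{K,N}.
\]
In particular \textit{the singular set of every limit of $N$-manifolds, collapsed or not, has dimension at most $N-2$} (Corollary \ref{cor:ricci}). The dimension estimate has an effective form whose constants do not depend on the volume (Theorem \ref{th:effective}). We also show that, for $k>N-2$, the measure $\haus^k$ is continuous along converging sequences of spaces of essential dimension at most $k$ (Theorem \ref{th:volume}). Thus the volume convergence theorem of \cite{Col97,CC97,DPG18} holds for $\haus^{N-1}$ on the class of collapsed limits of $N$-manifolds.

Together with the examples of Theorem \ref{th:examples}, these results locate the exact point at which the expectation of Cheeger and Colding breaks down. For $n\ge2$:
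\begin{itemize}
\item if $N<n+1$, then $\cS$ is $(n-1)$-rectifiable and has locally finite $\haus^{n-1}$ measure;
\item if $N=n+1$, then $\dim_H\cS\le n-1$, but $\haus^{n-1}$ may fail to be $\sigma$-finite on $\cS$, even for Ricci limits;
\item if $N>n+1$, then $\dim_H\cS$ may exceed $n-1$.
\end{itemize}

Let us describe the proof of the dimension estimate. The starting point is an observation from \cite{BPS}. Harmonic functions have Hessian in $L^2$, so a weighted maximal function argument propagates splitting to all scales outside a set that is small in every codimension less than two. Combined with a blow-up, this allows us to remove all the Euclidean directions. We are left with an $\RCD(0,N)$ space, for a possibly smaller $N$, and with a set $E$ on which the gradients of all harmonic functions vanish. In the non-collapsed theory one would now use two cone points to split a further line. Under collapse this is impossible, and indeed $E$ has positive dimension in the examples of \cite{PW22}.

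Our replacement for cone splitting is the following. Take disjoint balls $B_{r_i}(\xi_i)$, each containing a definite portion of $E$, and let $u_i$ be a Green function with pole $\xi_i$. By the refined Kato inequality, the function
\[
w_i:=\big(r_i^{N-1}|\nabla u_i|\big)^{\alpha}
\]
is subharmonic away from the pole for every $\alpha>\frac{N-2}{N-1}$. By the Bishop--Gromov inequality it is bounded on the boundary of its own ball. Since it vanishes on $E$, it is damped by every other ball. The maximum principle then bounds $\sum_iw_i$ independently of the number of balls. On the other hand $u_i$ has unit flux, so at unit distance $w_i$ has size $r_i^{\alpha(N-1)}$. Hence $\sum_ir_i^{\tau}\le C$ for every $\tau>N-2$.

Subharmonicity of powers of the gradient is classical. It underlies the monotonicity formulas of \cite{Col12,CM14}, and in the $\RCD$ setting it is due to Gigli and Violo \cite{GV23}; see also \cite{HP23}. The vanishing of harmonic gradients at singular points was studied in \cite{DPN23}. To our knowledge, the superposition argument is new.

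We do not settle the finer question of the size of $\cS$ relative to the reference measure. One may ask whether, apart from boundary points, $\cS$ always has zero $2$-capacity. Our estimates are in terms of Hausdorff measures, and when $n\le N-2$ they only bound the dimension of the whole space.

Section \ref{sec:prel} contains the background material. The packing estimate is proved in Section \ref{sec:packing} and the dimension estimates in Section \ref{sec:dim}. Section \ref{sec:rect} deals with rectifiability and volume convergence, and Section \ref{sec:examples} with the examples.

\section{Preliminaries and notations}\label{sec:prel}

\subsection{$\RCD$ spaces and their singular sets}
Throughout, $K\le0$, $1\le N<\infty$, and $(X,\sfd,\mm)$ is an $\RCD(K,N)$ space whose measure has full support. We refer to \cite[Section 1]{BPS} for the basic calculus and for pointed measured Gromov--Hausdorff (pmGH) convergence. The letters $C,c$ denote positive constants that may change from line to line. If $B$ is a ball, $\lambda B$ is the concentric ball with radius multiplied by $\lambda$. We write $F_t(x):=\fint_{B_t(x)}F\d\mm$, and $F^*(x):=\lim_{t\to0}F_t(x)$ when the limit exists.

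A pointed space $(X,\sfd,\mm,p)$ is \textit{normalized} if $\mm(B_1(p))=1$. Spheres are $\mm$-negligible, and normalized $\RCD(K,N)$ spaces form a pmGH-compact class. They are locally doubling and support a Poincar\'e inequality with dilation factor $2$. By the Bishop--Gromov inequality they satisfy
\begin{equation}\label{eq:BG}
\mm(B_t(x))\ge c_{K,N}\,t^N\qquad\text{for }x\in B_2(p),\ 0<t\le1 .
\end{equation}
In particular $\haus^s(X)=0$ for $s>N$. If $K=0$ and $X$ is non-compact, the Bishop--Gromov inequality also gives the Calabi--Yau bound
\begin{equation}\label{eq:CY}
\mm(B_R(p))\ge c_NR\qquad\text{for }R\ge1 .
\end{equation}

Set $X_{x,t}:=(X,t^{-1}\sfd,\mm/\mm(B_t(x)),x)$. The tangent cones at $x$ are the limits of $X_{x,t_i}$ with $t_i\downarrow0$. We denote by $\cR_k$ the set of points whose only tangent cone is $\R^k$. A space \textit{splits $\R^k$} if it is isomorphic to a product $\R^k\times Z$.

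\begin{theorem}\label{th:known}
The following hold.
\begin{itemize}
\item[(i)] There is an integer $n\le N$, the essential dimension, such that $\mm(X\setminus\cR_n)=0$ \cite{BS20}.
\item[(ii)] The essential dimension is lower semicontinuous under pmGH convergence of $\RCD(K,N)$ spaces \cite{Kit19}.
\item[(iii)] An $\RCD(0,N)$ space containing a line splits $\R$. If $\R^k\times Z$ is $\RCD(0,N)$ and $Z$ is not a point, then $N-k\ge1$ and $Z$ is $\RCD(0,N-k)$ \cite{Gig13}.
\item[(iv)] An $\RCD(0,N)$ space with $N<2$ is isometric to a point, a segment, a half-line, a line or a circle \cite{KL16}.
\end{itemize}
\end{theorem}

\begin{definition}
Let $k\ge0$ be an integer. Let $\delta_k(x,t)$ be the pmGH distance from $X_{x,t}$ to the class of normalized $\RCD(0,N)$ spaces that split $\R^{k+1}$, or $1$ if this class is empty. We set
\[
\cS^k:=\Big\{x:\liminf_{t\to0}\delta_k(x,t)>0\Big\},\qquad
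\Sigma^k:=\Big\{x:\limsup_{t\to0}\delta_k(x,t)>0\Big\},
\]
\[
\cS^k_{\eps,r}:=\big\{x:\ \delta_k(x,t)\ge\eps\ \text{ for all }t\in[r,1]\big\}.
\]
\end{definition}

The function $\delta_k$ is continuous, also along converging sequences of spaces, so these sets are Borel. By Theorem \ref{th:known}(ii), a tangent cone that splits $\R^n$ is equal to $\R^n$. Therefore
\begin{equation}\label{eq:SSigma}
\cS:=X\setminus\cR_n=\Sigma^{n-1},\qquad X=\Sigma^k\quad\text{for }k\ge n .
\end{equation}
A set is \textit{$k$-rectifiable} if, up to an $\haus^k$-negligible set, it is a countable union of sets that are bi-Lipschitz to subsets of $\R^k$.

\subsection{Harmonic functions}
A function $W\in H^{1,2}_{\rm loc}(\Omega)$ is subharmonic if $\int\nabla W\cdot\nabla\phi\d\mm\le0$ for every Lipschitz $\phi\ge0$ with compact support in $\Omega$. We use the standard potential theory of \cite{BB11}: the maximum principle, the Caccioppoli inequality and the weak Harnack inequality. For $K=0$ the last one provides $q_N\in(0,1)$ such that
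\begin{equation}\label{eq:harnack}
\Big(\fint_BU^{q_N}\d\mm\Big)^{1/q_N}\le C_N\operatorname*{ess\,inf}_BU\qquad\text{if $U\ge0$ is superharmonic in $5B$.}
\end{equation}

For a harmonic map $u=(u_1,\dots,u_k)$ we set
\[
A_u:=(\nabla u_a\cdot\nabla u_b)_{a,b},\qquad J_u:=\det A_u\ge0 .
\]
Let $B$ be a ball of radius $r$ and let $u$ be harmonic in $2B$. The next two estimates hold with constants depending only on $N$, $k$ and an upper bound for $|K|r^2$. By \cite{Jia14},
\begin{equation}\label{eq:gradient}
\|\nabla u\|_{L^\infty(B)}\le\frac Cr\Big(\fint_{2B}|u|^2\d\mm\Big)^{1/2},\qquad
\|\nabla\log u\|_{L^\infty(B)}\le\frac Cr\quad\text{if $k=1$ and $u>0$.}
\end{equation}
The second inequality implies Harnack's inequality on $B$. Moreover $A_u\in H^{1,2}_{\rm loc}$. If $|\nabla u|\le L$ in $2B$, the local Hessian estimate recalled in \cite[Section 1]{BPS} gives, for every constant matrix $A$,
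\begin{equation}\label{eq:hessian}
r^2\fint_B|\nabla A_u|^2\d\mm\le CL^2\Big(\fint_{2B}|A_u-A|\d\mm+|K|r^2L^2\Big).
\end{equation}

\begin{theorem}[{\cite[Theorem 3.4]{GV23}}]\label{th:kato}
Let $u$ be a harmonic function on an open subset of an $\RCD(0,N)$ space, with $N\ge2$. If $\alpha>\frac{N-2}{N-1}$, then $|\nabla u|^\alpha$ belongs to $H^{1,2}_{\rm loc}$ and is subharmonic.
\end{theorem}

\begin{proposition}\label{prop:stability}
Let $(X_i,\sfd_i,\mm_i,p_i)\to(Y,\sfd_Y,\mm_Y,p)$ be normalized $\RCD(K_i,N)$ spaces, with $K_i$ bounded.
\begin{itemize}
\item[(i)] Let $v$ be a harmonic map on $B_R(q)\subset Y$, let $q_i\to q$ and let $R'<R$. Then there are harmonic maps $v_i$ on $B_{R'}(q_i)$ converging uniformly to $v$. They have $|\nabla v_i|$ bounded in $L^\infty$ and $|\nabla A_{v_i}|$ bounded in $L^2$, and $A_{v_i}\to A_v$, $J_{v_i}\to J_v$ strongly in $L^1$.
\item[(ii)] Assume that $K_i\to0$ and $R_i\to\infty$. Let $u_i:B_{R_i}(p_i)\to\R^k$ be harmonic, with $u_i(p_i)=0$ and uniformly bounded gradients. Suppose that $\fint_{B_R(p_i)}|A_{u_i}-A|\d\mm_i\to0$ for every $R$, where $A$ is positive definite. Then $Y=\R^k\times Z$ and $p=(0,z)$. Along a subsequence, $u_i$ converges locally uniformly to the map $(a,\zeta)\mapsto A^{1/2}a$.
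\end{itemize}
\end{proposition}

Part (i) is the harmonic approximation theorem of \cite[Section 4]{AH18}, applied on a slightly larger ball and combined with \eqref{eq:gradient} and \eqref{eq:hessian}. It implies that the averages of $A_{v_i}$ and $J_{v_i}$ over converging balls converge. Part (ii) is the functional splitting argument of \cite[Section 3.1]{BPS} and \cite[Lemma 1.21]{ABS19}, applied to $A^{-1/2}u_i$.

\subsection{Sobolev functions and Hausdorff measures}
In this subsection $(X,\sfd,\mm,p)$ is normalized, constants depend on $K,N,s$, and
\begin{equation}\label{eq:s}
\max\{0,N-2\}<s\le N,\qquad\kappa:=\frac{s+2-N}{2}>0 .
\end{equation}
A measure $\mu$ is \textit{$s$-Frostman} if $\mu(B_t(x))\le t^s$ for all $x$ and $t$. Such a measure vanishes on $\haus^s$-negligible sets.

\begin{lemma}\label{lem:frostman}
Let $E\subset X$ be a Borel set with $\haus^s(E)>0$. Then there are $\theta>0$ and an $s$-Frostman measure $\mu\ne0$, concentrated on a compact subset of $E$, such that
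\[
\limsup_{t\to0}t^{-s}\mu(B_t(x))>\theta\qquad\text{for $\mu$-a.e.\ }x.
\]
\end{lemma}
\begin{proof}
By \cite{How95}, $E$ contains a compact set of positive and finite $\haus^s$ measure. The upper $s$-density of any such set lies between two positive constants at almost all of its points \cite[2.10.19]{Fed69}. By Egorov's theorem we can pass to a compact subset $E'$ of positive measure with $\haus^s(E'\cap B_t(x))\le C't^s$ for all $x,t$ and some $C'$. We take for $\mu$ the restriction of $\haus^s/C'$ to $E'$.
\end{proof}

As in \cite{BPS}, we use the weighted maximal function
\[
M_sg(x):=\sup_{0<t\le1}t^{N-s}\fint_{B_t(x)}g\d\mm .
\]

\begin{lemma}\label{lem:maximal}
Let $0\le g\in L^1(\mm)$ and $\Lambda>0$. Then $\{M_sg>\Lambda\}\cap B_2(p)$ is covered by open balls $B_j$, of radii $r_j$, such that
\[
\sum_j\big(r_j^s+\mm(B_j)\big)\le\frac C\Lambda\int g\d\mm .
\]
In particular $M_sg<\infty$ holds $\haus^s$-a.e.
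\end{lemma}
\begin{proof}
Each point $x$ of the set has a radius $t\le1$ with $\Lambda t^{s-N}\mm(B_t(x))<\int_{B_t(x)}g\d\mm$. By \eqref{eq:BG} and \eqref{eq:s}, we have $t^s+\mm(B_t(x))\le Ct^{s-N}\mm(B_t(x))$. We conclude by the $5r$-covering lemma and the doubling property.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $\Omega\subset X$ be open, $F\in H^{1,2}(\Omega)$ and $0<\rho\le1/2$. Set $\Omega_\rho:=\{x\in B_2(p):B_{2\rho}(x)\subset\Omega\}$.
\begin{itemize}
\item[(i)] If $x\in\Omega_\rho$ and $M_s(\chi_\Omega|\nabla F|^2)(x)\le\Lambda$, then $F^*(x)$ exists and
\[
\fint_{B_t(x)}|F-F^*(x)|\d\mm\le C\sqrt\Lambda\,t^\kappa\qquad\text{for }t\le\rho .
\]
\item[(ii)] If $\mu$ is $s$-Frostman and concentrated on $\Omega_\rho$, then $F^*$ exists $\mu$-a.e.\ and
\[
\int|F^*-F_\rho|^2\d\mu\le C\rho^{2\kappa}\int_\Omega|\nabla F|^2\d\mm .
\]
\end{itemize}
\end{lemma}
\begin{proof}
For $x\in\Omega_\rho$ and $t\le\rho$, the Poincar\'e inequality gives
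\[
|F_{t/2}(x)-F_t(x)|\le C\fint_{B_t(x)}|F-F_t(x)|\d\mm\le Ct\Big(\fint_{B_{2t}(x)}|\nabla F|^2\d\mm\Big)^{1/2}.
\]
In case (i) the last term is at most $C\sqrt\Lambda t^\kappa$, and we sum over dyadic scales.

In case (ii), $F^*$ exists $\mu$-a.e.\ by (i) and Lemma \ref{lem:maximal}. By \eqref{eq:BG} and Fubini's theorem,
\[
\int|F_{t/2}-F_t|^2\d\mu\le Ct^{2-N}\int_\Omega|\nabla F|^2(y)\,\mu(B_{2t}(y))\d\mm(y)\le Ct^{2\kappa}\int_\Omega|\nabla F|^2\d\mm .
\]
We take square roots and sum over $t=2^{-j}\rho$.
\end{proof}

\section{A packing estimate for critical points of harmonic functions}\label{sec:packing}

In this section we bound the size of the set on which every harmonic function has vanishing gradient. We first make this notion precise.

\begin{definition}
The rank $\rk(x)$ of a point $x\in X$ is the supremum of the integers $j\ge1$ for which there is a harmonic map $u$, from a neighbourhood of $x$ to $\R^j$, with
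\begin{equation}\label{eq:rank}
\limsup_{t\to0}\,(J_u)_t(x)>0 .
\end{equation}
If there is no such integer we set $\rk(x):=0$. We write $\cD^k(X):=\{x:\rk(x)\le k\}$.
\end{definition}

\begin{remark}\label{rm:countable}
For each $j\ge1$ there is a countable family $\cU_j$ of pairs $(B,u)$ with the following properties. Each $B$ is a ball of radius at most $1/2$, each $u:16B\to\R^j$ is bounded and harmonic, and $\rk(x)\ge j$ if and only if \eqref{eq:rank} holds for some $(B,u)\in\cU_j$ with $x\in B$. In particular $\cD^k(X)$ is Borel.

To see this, note first that \eqref{eq:rank} is preserved when components of $u$ are dropped, since gradients are locally bounded. Now take balls $B$ with rational radii and centres in a countable dense set. For each of them take a countable uniformly dense subset of the maps that are harmonic in $16B$ and continuous on its closure. By \eqref{eq:gradient}, uniform convergence of such maps implies convergence of $J_u$ in $L^\infty(B)$, which proves the claim.
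\end{remark}

\begin{theorem}\label{th:critical}
Let $(X,\sfd,\mm)$ be a non-compact $\RCD(0,N)$ space, with $N\ge2$. Then $\dim_H\cD^0(X)\le N-2$.
\end{theorem}

The theorem is a consequence of the following packing estimate. For the rest of the section $X$ is as in Theorem \ref{th:critical} and $N-2<s\le N$.

\begin{proposition}\label{prop:packing}
Let $\mu$ be an $s$-Frostman measure concentrated on $\cD^0(X)$. Let $p\in X$, $\theta>0$ and $N-2<\tau<N-1$. Consider finitely many points $\xi_i\in B_1(p)$ and radii $r_i\le1/20$ such that the balls $B_{20r_i}(\xi_i)$ are disjoint and $\mu(B_{r_i}(\xi_i))\ge\theta r_i^s$. Then
\[
\sum_ir_i^\tau\le C_{N,s,\theta,\tau}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:critical}]
Suppose that $\haus^s(\cD^0(X))>0$ for some $s\in(N-2,N]$. Take $\mu$ and $\theta$ from Lemma \ref{lem:frostman}, and a point $p$ with $\mu(B_1(p))>0$. Fix $\tau$ with $N-2<\tau<\min\{s,N-1\}$, and let $\delta\in(0,1/20)$.

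For $\mu$-a.e.\ $\xi\in B_1(p)$ there is $r\le\delta$ with $\mu(B_r(\xi))\ge\theta r^s$. By the $5r$-covering lemma we can select countably many such pairs $(\xi_i,r_i)$ so that the balls $B_{20r_i}(\xi_i)$ are disjoint and the balls $B_{100r_i}(\xi_i)$ cover $\mu$-almost all of $B_1(p)$. Applying Proposition \ref{prop:packing} to finite subfamilies, we get
\[
\mu(B_1(p))\le\sum_i(100r_i)^s\le C\delta^{s-\tau}.
\]
For $\delta$ small this is a contradiction.
\end{proof}

The proof of Proposition \ref{prop:packing} requires two lemmas. The first one provides Green potentials with the natural gradient bound. The space may be parabolic, so we renormalize by additive constants as in the construction of Li and Tam \cite{LT87}.

\begin{lemma}\label{lem:potential}
Let $\xi\in X$ and $r>0$. Set $V(t):=\mm(B_t(\xi))$ and $f:=\chi_{B_{r/4}(\xi)}/V(r/4)$. Then there is $u\in H^{1,2}_{\rm loc}(X)$ such that $-\Delta u=f$ and, for every $\rho\ge r$,
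\begin{equation}\label{eq:potential}
|\nabla u|\le C_N\frac{\rho}{V(\rho)}\qquad\text{$\mm$-a.e.\ in }B_{2\rho}(\xi)\setminus B_\rho(\xi).
\end{equation}
\end{lemma}
\begin{proof}
Balls are centred at $\xi$ unless otherwise indicated. For $R\ge8r$ let $G_R\in H_0^{1,2}(B_R)$ solve $-\Delta G_R=f$. It is positive and continuous in $B_R$. We first check that
\begin{equation}\label{eq:intG}
\int G_R\d\mm\le CR^2 .
\end{equation}
Let $e\in H^{1,2}_0(B_R)$ solve $-\Delta e=1$. Since $X$ is non-compact, there is a point $q$ with $\sfd(q,\xi)=2R$. By Laplacian comparison, $\psi:=R^{-N}-\sfd(q,\cdot)^{-N}$ satisfies $\psi\ge0$ and $-\Delta\psi\ge2N(3R)^{-N-2}$ in $B_R$. Hence $e\le CR^2$ by the maximum principle. As $\int G_R\d\mm=\int ef\d\mm$, this proves \eqref{eq:intG}.

Let $\rho\ge r$. For $y\in\bar B_{2\rho}\setminus B_\rho$, the function $G_{8\rho}$ is positive and harmonic in $B_{\rho/2}(y)$. Thus \eqref{eq:gradient}, \eqref{eq:intG} and the doubling property give
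\begin{equation}\label{eq:G8}
G_{8\rho}+\rho|\nabla G_{8\rho}|\le C\frac{\rho^2}{V(\rho)}\qquad\text{in }\bar B_{2\rho}\setminus B_\rho .
\end{equation}

Now let $R\ge8\rho$, and let $\ell=G_R(y)$ be the maximum of $G_R$ on the sphere of radius $\rho$. By the maximum principle, $G_R\le\ell$ in $B_R\setminus B_\rho$. The function $H:=\ell-G_R+G_{8\rho}$ is harmonic in $B_{8\rho}$ and nonnegative outside $B_\rho$. Hence it is nonnegative in all of $B_{8\rho}$. Moreover $H(y)=G_{8\rho}(y)\le C\rho^2/V(\rho)$. By \eqref{eq:gradient},
\begin{equation}\label{eq:GR}
|\nabla(G_R-G_{8\rho})|=|\nabla H|\le C\frac{\rho}{V(\rho)}\qquad\text{in }B_{2\rho}.
\end{equation}
This bound does not depend on $R$. So $G_R-G_R(\xi)$ converges locally uniformly, along a sequence $R\to\infty$, to a function $u$. For every $\rho\ge r$ the difference $u-G_{8\rho}$ is harmonic in $B_{2\rho}$ and obeys the bound in \eqref{eq:GR}. Together with \eqref{eq:G8}, this proves the lemma.
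\end{proof}

The second lemma says that a subharmonic function which vanishes on a large set stays a definite amount below its supremum nearby.

\begin{lemma}\label{lem:damping}
For every $\theta>0$ there is $\gamma=\gamma_{N,s,\theta}\in(0,1)$ with the following property. Let $\mu$ be $s$-Frostman, with $\mu(B_r(\xi))\ge\theta r^s$. Let $W$ be subharmonic in $B_{20r}(\xi)$, with $0\le W\le S$ and $W^*=0$ $\mu$-a.e.\ in $B_r(\xi)$. Then $W\le(1-\gamma)S$ holds $\mm$-a.e.\ in $B_{2r}(\xi)$.
\end{lemma}
\begin{proof}
After rescaling we may assume that $r=1$, $S=1$ and $\mm(B_1)=1$, all balls being centred at $\xi$. The function $U:=1-W$ is superharmonic and takes values in $[0,1]$. Put $a:=\int_{B_4}U\d\mm$.

By \cite[Lemma 3.1]{MN19} there is a cut-off function $\eta\ge0$, equal to $1$ on $B_2$ and to $0$ outside $B_4$, with $|\Delta\eta|\le C$. Testing the superharmonicity of $U$ with $(1-U)\eta$, we obtain
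\[
\int_{B_2}|\nabla U|^2\d\mm\le\int(1-U)\nabla U\cdot\nabla\eta\d\mm=-\int\Big(U-\frac{U^2}2\Big)\Delta\eta\d\mm\le Ca .
\]
In $B_1$ we have $U^*=1$ $\mu$-a.e., while $U_{1/2}\le Ca$. Lemma \ref{lem:trace}(ii) therefore gives
\[
\theta\le\int_{B_1}|U^*|^2\d\mu\le C(a+a^2),
\]
so that $a\ge c_{N,s,\theta}$. Since $U^{q_N}\ge U$, the weak Harnack inequality \eqref{eq:harnack} yields $U\ge\gamma$ in $B_4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:packing}]
Normalize $\mm$ so that $\mm(B_1(p))=1$, and write $B_i:=B_{r_i}(\xi_i)$. Let $\alpha:=\tau/(N-1)$, so that $\frac{N-2}{N-1}<\alpha<1$. Let $u_i$ be given by Lemma \ref{lem:potential} for $\xi_i$ and $r_i$, and set
\[
w_i:=r_i^\tau|\nabla u_i|^\alpha,\qquad W:=\sum_iw_i,\qquad\Omega:=X\setminus\bigcup_i\bar B_i .
\]
By Theorem \ref{th:kato}, $w_i$ is subharmonic in $X\setminus\bar B_i$. By the definition of $\cD^0(X)$ and Jensen's inequality, $w_i^*=0$ at every point of $\cD^0(X)\setminus\bar B_i$. By \eqref{eq:potential} and \eqref{eq:BG},
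\begin{equation}\label{eq:own}
w_i\le Cr_i^{\tau+\alpha(1-N)}=C\qquad\text{in }2B_i\setminus\bar B_i .
\end{equation}
Finally, for $R\ge2$ and with a constant $C'$ that may depend on the family of balls,
\begin{equation}\label{eq:far}
W^{1/\alpha}\le C'\frac{R}{\mm(B_R(p))}\qquad\text{in }B_{2R}(p)\setminus B_R(p).
\end{equation}
In view of \eqref{eq:potential} and \eqref{eq:CY}, the number $S:=\operatorname{ess\,sup}_\Omega W$ is finite.

\textbf{Step 1.} We bound $W$ near the balls. The function $W-w_i$ is subharmonic in the whole ball $20B_i$. It is at most $S$ in $20B_i\setminus\bar B_i$, hence in $20B_i$ by the maximum principle. Its precise representative vanishes $\mu$-a.e.\ in $B_i$. Lemma \ref{lem:damping} and \eqref{eq:own} give
\begin{equation}\label{eq:near}
W\le\ell:=(1-\gamma)S+C\qquad\text{in }2B_i\setminus\bar B_i,\ \text{ for every }i .
\end{equation}

\textbf{Step 2.} We show that $S\le C/\gamma$. Define $T:=(W-\ell)_+^{1/\alpha}$ in $\Omega$, and $T:=0$ in $\bigcup_i2B_i$. The two definitions agree on the overlap by \eqref{eq:near}. The function $t\mapsto(t-\ell)_+^{1/\alpha}$ is convex and nondecreasing, and subharmonicity is a local property. So $T$ is subharmonic on all of $X$. By the Caccioppoli inequality and \eqref{eq:far},
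\[
\int_{B_R(p)}|\nabla T|^2\d\mm\le\frac4{R^2}\int_{B_{2R}(p)\setminus B_R(p)}T^2\d\mm\le\frac{C''}{\mm(B_R(p))}.
\]
The right-hand side tends to $0$ as $R\to\infty$, by \eqref{eq:CY}. Thus $T$ is constant, hence zero. This means that $S\le\ell$, that is, $S\le C/\gamma$.

\textbf{Step 3.} We bound $S$ from below. Let $P:=B_3(p)\setminus B_2(p)\subset\Omega$. Test the equation for $u_i$ with a $1$-Lipschitz function that equals $1$ on $B_2(p)$ and $0$ outside $B_3(p)$. This gives $\int_P|\nabla u_i|\d\mm\ge1$. On the other hand $|\nabla u_i|\le C$ in $P$ by \eqref{eq:potential}. As $\alpha<1$, it follows that $\int_P|\nabla u_i|^\alpha\d\mm\ge c$. Therefore
\[
c\sum_ir_i^\tau\le\int_PW\d\mm\le3^NS\le\frac C\gamma . \qedhere
\]
\end{proof}

\section{Dimension of the singular set}\label{sec:dim}

The main result of this section is the following.

\begin{theorem}\label{th:dim}
Let $(X,\sfd,\mm)$ be an $\RCD(K,N)$ space and let $k\ge0$ be an integer. Then
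\[
\dim_H\cD^k(X)\le\max\{k,N-2\}\qquad\text{and}\qquad\dim_H\Sigma^k\le\max\{k,N-2\}.
\]
In particular, if $X$ has essential dimension $n\ge1$, then $\dim_H\cS\le\max\{n-1,N-2\}$.
\end{theorem}

\begin{corollary}\label{cor:ricci}
Let $X$ be a pointed Gromov--Hausdorff limit of complete $N$-manifolds without boundary, with $N\ge2$ and $\Ric\ge-(N-1)$. Then $\dim_H\cS\le N-2$.
\end{corollary}
\begin{proof}
If the sequence is non-collapsed, this is proved in \cite[Section 6]{CC97}. Otherwise $\dim_HX\le N-1$ by \cite[Theorem 3.1]{CC97}. With a renormalized limit measure, $X$ is then an $\RCD(-(N-1),N)$ space with $n\le N-1$, and Theorem \ref{th:dim} applies.
\end{proof}

Since Theorem \ref{th:dim} holds on a compact class of spaces, it improves to an effective estimate.

\begin{theorem}\label{th:effective}
Let $k\ge0$ be an integer, $\eps>0$ and $s>\max\{k,N-2\}$. There is $C=C_{K,N,k,\eps,s}$ with the following property. In every $\RCD(K,N)$ space, for every $p$ and $0<r<1$, the set $\cS^k_{\eps,r}\cap B_1(p)$ is covered by at most $Cr^{-s}$ balls of radius $r$.
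\end{theorem}

\begin{remark}
On a complete $N$-manifold with $\Ric\ge-(N-1)$, Theorem \ref{th:effective} and Bishop's inequality give
\[
\vol\big(B_r(\cS^{N-2}_{\eps,r}\cap B_1(p))\big)\le C_{N,\eps,\eta}\,r^{2-\eta}\qquad\text{for every }\eta>0 .
\]
This is the analogue of the estimate of \cite{CN13} for the top stratum, with no lower bound on $\vol(B_1(p))$.
\end{remark}

\subsection{Dimension reduction}
We first relate the rank to the splitting of tangent cones.

\begin{lemma}\label{lem:split}
Let $s$ satisfy \eqref{eq:s} and let $j\ge1$. At $\haus^s$-a.e.\ point $x$ with $\rk(x)\ge j$, every tangent cone splits $\R^j$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:maximal}, for $\haus^s$-a.e.\ $x$ we have $M_s(\chi_{4B}|\nabla A_u|^2)(x)<\infty$ for all $(B,u)\in\cU_j$. Let $x$ be such a point, with $\rk(x)\ge j$. Choose $(B,u)\in\cU_j$ such that $x\in B$ and \eqref{eq:rank} holds. By Lemma \ref{lem:trace}(i), $\fint_{B_t(x)}|A_u-A_u^*(x)|\d\mm\to0$ as $t\to0$. Since $A_u$ is bounded, $\det A_u^*(x)=\lim_{t\to0}(J_u)_t(x)>0$. We conclude by applying Proposition \ref{prop:stability}(ii) to the maps $(u-u(x))/t_i$ on the spaces $X_{x,t_i}$.
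\end{proof}

The next proposition shows that an upper bound on the rank passes to a suitable blow-up. It replaces the use of volume monotonicity in Federer's dimension reduction.

\begin{proposition}\label{prop:reduction}
Let $j\ge0$ be an integer and let $s>j$ satisfy \eqref{eq:s}. If $\haus^s(\{\rk=j\})>0$, then $X$ has a tangent cone $\R^j\times Z$ such that $\haus^{s-j}(\cD^0(Z))>0$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:frostman} to $\{\rk=j\}$ to get $\mu$ and $\theta$. By Lemma \ref{lem:split} we can choose a point $x$ and radii $t_i\downarrow0$ such that $\mu(B_{t_i}(x))\ge\theta t_i^s$ and $X_i:=X_{x,t_i}$ converges to a product $Y=\R^j\times Z$. Let $\mu_i$ be the restriction of $t_i^{-s}\mu$ to $B_{t_i}(x)$. These measures are $s$-Frostman on $X_i$, are concentrated on the unit balls, and have mass between $\theta$ and $1$. A subsequence converges weakly to a compactly supported $s$-Frostman measure $\mu_\infty\neq0$ on $Y$.

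We claim that $\mu_\infty$ is concentrated on $\cD^j(Y)$. Let $(B,v)$ belong to the family $\cU_{j+1}$ of $Y$. Let $v_i:8B^i\to\R^{j+1}$ be the approximations given by Proposition \ref{prop:stability}(i), where the balls $B^i\subset X_i$ converge to $B$. Since $\mu_i$ is concentrated on points of rank $j$, we have $J_{v_i}^*=0$ $\mu_i$-a.e.\ in $B^i$. Moreover $|\nabla J_{v_i}|$ is bounded in $L^2(4B^i)$. So Lemma \ref{lem:trace}(ii) gives
\[
\int_{B^i}|(J_{v_i})_\rho|^2\d\mu_i\le C_v\,\rho^{2\kappa}
\]
for every $\rho$ smaller than the radius of $B$. For fixed $\rho$, the functions $(J_{v_i})_\rho$ converge uniformly to the continuous function $(J_v)_\rho$. Hence $\int_B|(J_v)_\rho|^2\d\mu_\infty\le C_v\rho^{2\kappa}$. Letting $\rho\to0$ and using Lemma \ref{lem:trace}(ii) on $Y$, we find that $J_v^*=0$ $\mu_\infty$-a.e.\ in $B$. As $\cU_{j+1}$ is countable, the claim follows.

Next we observe that $\cD^j(Y)\subset\R^j\times\cD^0(Z)$. Indeed, if $z\notin\cD^0(Z)$, there is a function $h$, harmonic near $z$, with $\limsup_{t\to0}(|\nabla h|^2)_t(z)>0$. The map $v(a,\zeta):=(a,h(\zeta))$ is harmonic on the product, and $J_v(a,\zeta)=|\nabla h|^2(\zeta)$. Balls in $Y$ are comparable to products of balls, so $v$ satisfies \eqref{eq:rank} at every point $(a,z)$.

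Consequently the projection $\nu$ of $\mu_\infty$ to $Z$ is a nonzero measure concentrated on $\cD^0(Z)$. For $t\le1$, the part of $\R^j\times B_t(z)$ lying in the support of $\mu_\infty$ is covered by $Ct^{-j}$ balls of radius $2t$. Thus $\nu(B_t(z))\le Ct^{s-j}$, which implies $\haus^{s-j}(\cD^0(Z))>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dim}]
Let $s>\max\{k,N-2\}$. We show that $\cD^k(X)$ and $\Sigma^k$ are $\haus^s$-negligible. We may assume $s\le N$.

Suppose that $\haus^s(\cD^k(X))>0$. Then $\haus^s(\{\rk=j\})>0$ for some $j\le k$. Proposition \ref{prop:reduction} gives a space $Z$ with $\haus^{s-j}(\cD^0(Z))>0$. As $s>j$, this space is not a point, so it is $\RCD(0,N-j)$ by Theorem \ref{th:known}(iii).

Apply Proposition \ref{prop:reduction} again, to $Z$, with $(0,s-j,N-j)$ in place of $(j,s,N)$. We obtain a tangent cone $Z'$ of $Z$ with $\haus^{s-j}(\cD^0(Z'))>0$. Being tangent to a nontrivial geodesic space, $Z'$ is non-compact. It is $\RCD(0,N')$ with $N':=\max\{N-j,2\}$. Since $s-j>N'-2$, this contradicts Theorem \ref{th:critical}.

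Hence $\haus^s(\cD^k(X))=0$. By Lemma \ref{lem:split} with $j=k+1$, also $\haus^s(\Sigma^k\setminus\cD^k(X))=0$. The last assertion follows from \eqref{eq:SSigma}.
\end{proof}

\subsection{Proof of Theorem \ref{th:effective}}
We claim that there is $\rho\in(0,1/2)$, depending only on $K,N,k,\eps,s$, with the following property. In every $\RCD(K,N)$ space, $\cS^k_{\eps,\rho}\cap\bar B_1(p)$ is covered by finitely many balls with radii $t_j\in[\rho,1/2]$ such that $\sum_jt_j^s\le1$.

Suppose that this fails for $\rho=1/i$ in normalized spaces $(X_i,p_i)$. We may assume that they converge to $(Y,q)$. All limit points of the sets $\cS^k_{\eps,1/i}\cap\bar B_1(p_i)$ belong to the compact set
\[
\{y\in\bar B_1(q):\ \delta_k(y,t)\ge\eps\ \text{ for all }0<t\le1\}\subset\Sigma^k(Y).
\]
By Theorem \ref{th:dim} this set is $\haus^s$-negligible. So it is covered by finitely many open balls with radii $t_j\le1/2$ and $\sum_jt_j^s\le1$. For large $i$, balls with the same radii and converging centres cover $\cS^k_{\eps,1/i}\cap\bar B_1(p_i)$. This contradiction proves the claim.

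Now start from the ball $B_1(p)$. Whenever a ball $B_t(x)$ of the current covering has $\rho t\ge r$, apply the claim in $X_{x,t}$ and replace $B_t(x)$ by the resulting balls. The new family still covers $\cS^k_{\eps,r}\cap B_1(p)$, and the sum of the $s$-th powers of the radii does not increase. The process ends with balls whose radii lie in $[r,r/\rho)$. There are at most $r^{-s}$ of them, and each is covered by $C_{K,N,\rho}$ balls of radius $r$. \qed

\section{Rectifiability and volume convergence}\label{sec:rect}

Above the threshold $N-2$, the dimension estimate improves to a measure estimate.

\begin{theorem}\label{th:rect}
Let $(X,\sfd,\mm)$ be an $\RCD(K,N)$ space and let $k\ge1$ be an integer with $k>N-2$. Then $\Sigma^k$ is $k$-rectifiable, and
\[
\haus^k(\Sigma^k\cap B_r(p))\le C_{K,N}\,r^k\qquad\text{for all }p\in X,\ 0<r\le1 .
\]
\end{theorem}

By \eqref{eq:SSigma}, the choices $k=n$ and $k=n-1$ give the following.

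\begin{corollary}
Let $X$ be an $\RCD(K,N)$ space of essential dimension $n\ge2$.
\begin{itemize}
\item[(i)] If $N<n+2$, then $X$ is $n$-rectifiable and $\haus^n(B_1(p))\le C_{K,N}$.
\item[(ii)] If $N<n+1$, then $\cS$ is $(n-1)$-rectifiable and $\haus^{n-1}(\cS\cap B_1(p))\le C_{K,N}$.
\end{itemize}
\end{corollary}

For non-collapsed spaces, part (ii) with a constant depending on the volume is due to \cite{BNS22}.

\begin{theorem}\label{th:volume}
Let $k\ge1$ be an integer with $k>N-2$. Let $(X_i,\sfd_i,\mm_i,p_i)$ be $\RCD(K,N)$ spaces of essential dimension at most $k$, converging in the pmGH sense to $(X,\sfd,\mm,p)$. Then the measures $\haus^k$ on $X_i$ converge weakly to the measure $\haus^k$ on $X$.
\end{theorem}

Both theorems are trivial for $k>N$. So we assume that $s:=k$ satisfies \eqref{eq:s}, and we let $\kappa$ be the corresponding exponent.

Theorem \ref{th:rect} rests on two propositions. The first one deals with the part of $\Sigma^k$ on which a given harmonic map to $\R^k$ is nondegenerate.

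\begin{proposition}\label{prop:chart}
Let $L,\Lambda>0$ and $0<\rho\le1/2$. Let $u:\Omega\to\R^k$ be harmonic, with $|\nabla u|\le L$. Let $F\subset\Sigma^k\cap\bar B_1(p)$ be a Borel set such that, for every $x\in F$, we have $B_{2\rho}(x)\subset\Omega$ and
\begin{equation}\label{eq:good}
A_u^*(x)\ge I,\qquad\fint_{B_t(x)}|A_u-A_u^*(x)|\d\mm\le\Lambda t^\kappa\quad\text{for }t\le\rho .
\end{equation}
Then $F$ is $k$-rectifiable and $\haus^k(F)\le C_{K,N,L,\Lambda,\rho}$.
\end{proposition}

The second one covers the rest of $\Sigma^k$ by balls of small total content.

\begin{proposition}\label{prop:cover}
There is $C_0=C_0(K,N)$ such that, in every $\RCD(K,N)$ space,
\[
\Sigma^k\cap\bar B_1(p)\subset F\cup\bigcup_jB_{r_j}(x_j),
\]
where $F$ is $k$-rectifiable, $\haus^k(F)\le C_0$ and $\sum_jr_j^k\le1/2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:rect}]
By scaling we may take $r=1$. Apply Proposition \ref{prop:cover}, then apply it again in each rescaled ball $B_{r_j}(x_j)$, and continue in this way. After $m$ steps, $\Sigma^k\cap B_1(p)$ is covered by a rectifiable set of measure at most $2C_0$ and by balls whose radii satisfy $\sum r^k\le2^{-m}$. The points that never enter the rectifiable part therefore form an $\haus^k$-negligible set.
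\end{proof}

\subsection{Proof of Proposition \ref{prop:chart}}
Near points of $F$, at small scales, the space looks like $\R^k\times Z$ with $Z$ of dimension at most one. The idea is that points of $\Sigma^k$ can only sit at the ends of $Z$, so that $u$ has bounded multiplicity on $F$.

We say that $y\in\Omega$ is \textit{$t$-vertical over $x$} if
\[
|\sfd(x,y)-t|<t/10\qquad\text{and}\qquad|u(y)-u(x)|<t/10 .
\]
We say that $x$ is \textit{thick at scale $t$} if such a point exists. We say that $x$ is \textit{two-sided at scale $t$} if there are two such points $y_\pm$ with $\sfd(y_+,y_-)>3t/2$.

\textbf{Step 1.} There is $t_0\in(0,\rho)$, depending only on $K,N,L,\Lambda,\rho$, such that the following hold for $x,x'\in F$ and $t\le t_0$.
\begin{itemize}
\item[(a)] If $x$ is two-sided at scale $t$, then it is two-sided at scale $t/2$.
\item[(b)] If $x$ is thick at scale $t$, then it is thick at every scale in $[t/4,t/2]$.
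\item[(c)] If $x$ is thick at scale $5t$ and $x'$ is $t$-vertical over $x$, then $x$ or $x'$ is two-sided at scale $t/2$.
\end{itemize}

Suppose that one of these fails along a sequence of data with $t_i\to0$. Rescale the spaces at $x_i$, and the maps $u_i-u_i(x_i)$, by $1/t_i$. By \eqref{eq:good} and Proposition \ref{prop:stability}(ii), a subsequence converges to $\R^k\times Z$ with base point $(0,z)$. The maps converge to $(a,\zeta)\mapsto A^{1/2}a$, where $A\ge I$. Since $N-k<2$, Theorem \ref{th:known} shows that $Z$ is a point, an interval or a circle.

Let $(a,\zeta)$ be a limit of points that are $\lambda t_i$-vertical over $x_i$. Then $|a|\le\lambda/10$, and hence
\begin{equation}\label{eq:vertical}
0.89\lambda\le\sfd_Z(z,\zeta)\le1.1\lambda .
\end{equation}
Conversely, consider two points of the limit with the same $\R^k$-component and at distance $\lambda>0$. For large $i$, any approximations of them are $\lambda t_i$-vertical over each other.

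In case (a) we obtain $\zeta_\pm$ satisfying \eqref{eq:vertical} with $\lambda=1$, and with $\sfd_Z(\zeta_+,\zeta_-)\ge1.48$. Geodesics from $z$ to $\zeta_\pm$ must then leave $z$ in opposite directions. If $Z$ is a circle, its length is at least $2.96$. So $z$ is the midpoint of a minimizing geodesic of length $1$, and $x_i$ is two-sided at scale $t_i/2$ for large $i$.

In case (b), pass to a subsequence along which the offending scales, divided by $t_i$, converge to some $\lambda\in[1/4,1/2]$. The point at distance $\lambda$ from $z$ on a geodesic to $\zeta$ shows that $x_i$ is thick at those scales for large $i$.

In case (c), let $(a',z')$ be the limit of $x_i'$. Then $0.89\le\sfd_Z(z,z')\le1.1$, and there is $\zeta$ with $\sfd_Z(z,\zeta)\ge4.4$. If geodesics from $z$ to $z'$ and to $\zeta$ leave in opposite directions, then $z$ is the midpoint of a minimizing geodesic of length $1$. Otherwise $z'$ lies on the geodesic to $\zeta$, and it is such a midpoint. So $x_i$ or $x_i'$ is two-sided at scale $t_i/2$ for large $i$.

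In each case we have reached a contradiction.

\textbf{Step 2.} No point $x\in F$ is two-sided at a scale $t\le t_0$. Otherwise, by (a), it is two-sided at all the scales $2^{-j}t$. Consider any tangent cone at $x$. As in Step 1, it has the form $\R^k\times Z$. For arbitrarily large $\lambda$, there are geodesics of length at least $0.89\lambda$ that leave $z$ in opposite directions. Hence $Z$ is a line. Thus every tangent cone at $x$ splits $\R^{k+1}$, contradicting $x\in\Sigma^k$.

\textbf{Step 3.} After splitting $F$ into a controlled number of pieces, we may assume that $\diam F\le t_0$. Then $u$ is $CL$-Lipschitz on $F$. Call two distinct points $x,y\in F$ \textit{partners} if $|u(x)-u(y)|<\sfd(x,y)/10$. We claim that
\begin{equation}\label{eq:partners}
\sfd(x,x')>\sfd(x,y)/10\qquad\text{whenever $x'$ and $y$ are partners of $x$.}
\end{equation}
Indeed, $x$ is thick at scale $\sfd(x,y)$, hence at all scales up to $\sfd(x,y)/2$ by (b). If \eqref{eq:partners} failed, then (c) with $t=\sfd(x,x')$ would contradict Step 2.

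By \eqref{eq:partners}, each point of $F$ is at positive distance from the set of its partners. So $F$ is the union over $j$ of the relatively closed sets of points having no partner at distance less than $1/j$. We can therefore partition $F$ into countably many Borel sets $F_l$ on which $|u(x)-u(y)|\ge\sfd(x,y)/10$. In particular $F$ is rectifiable.

Any two points of a fibre $F\cap u^{-1}(a)$ are partners. Fix two of them, $x$ and $y$, and let $t:=\sfd(x,y)$. By \eqref{eq:partners}, the fibre is contained in $B_{10t}(x)$ and is $t/100$-separated. By the doubling property it has at most $C_{K,N}$ points. Hence
\[
\haus^k(F)\le10^k\sum_l\Leb^k(u(F_l))\le C_{K,N}\,\Leb^k(u(F))\le C .
\]
This completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:cover}}
By compactness it is enough to consider a converging sequence of normalized spaces $(X_i,p_i)\to(Y,q)$, and to find one constant $C_0$ that works for all large $i$.

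\textbf{Step 1.} We choose finitely many harmonic maps on $Y$. Let $(B_l,u^l)_{l\ge1}$ enumerate the family $\cU_k$ of $Y$. Pick $c_l>0$ such that $g:=\sum_lc_l\chi_{4B_l}|\nabla A_{u^l}|^2$ is integrable. By Theorem \ref{th:dim}, $\haus^k(\cD^{k-1}(Y))=0$. So, by Lemma \ref{lem:maximal}, there are $\Lambda>0$ and a countable family $\mathcal O$ of open balls, with $\sum r^k\le1/4$, that covers
\[
\big(\cD^{k-1}(Y)\cup\{M_kg>\Lambda\}\big)\cap\bar B_1(q).
\]
Let $P$ be the compact set of points of $\bar B_1(q)$ not covered by $\mathcal O$.

By Lemma \ref{lem:trace}(i), $(A_{u^l})_t\to A^*_{u^l}$ uniformly on $P\cap B_l$. In particular $A^*_{u^l}$ is continuous there. Each $x\in P$ has rank at least $k$, so it lies in some $B_l$ for which $A^*_{u^l}(x)$ is positive definite. Since $P$ is compact, after multiplying the maps by a constant we find $l_0$ such that
\begin{equation}\label{eq:finite}
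\text{every $x\in P$ lies in some $B_l$, $l\le l_0$, with $A^*_{u^l}(x)\ge4I$.}
\end{equation}

\textbf{Step 2.} We transfer these maps to $X_i$. For $l\le l_0$ let $u_i^l:8B^i_l\to\R^k$ be given by Proposition \ref{prop:stability}(i). Their gradients are bounded by a constant $L$, and the functions
\[
g_i:=\sum_{l\le l_0}\chi_{4B_l^i}|\nabla A_{u_i^l}|^2
\]
are bounded in $L^1$. By Lemma \ref{lem:maximal} there is $\Lambda'$, independent of $i$, such that $\{M_kg_i>\Lambda'\}\cap\bar B_1(p_i)$ is covered by balls with $\sum r^k\le1/4$.

Now fix $\rho>0$ smaller than the radii of $B_1,\dots,B_{l_0}$. We take it so small that $C\sqrt{\Lambda'}\rho^\kappa\le1$, with $C$ as in Lemma \ref{lem:trace}(i), and that $|(A_{u^l})_\rho-A^*_{u^l}|\le1$ on $P\cap B_l$ for $l\le l_0$. By \eqref{eq:finite}, the open sets $\{x\in B_l:(A_{u^l})_\rho(x)>2I\}$, $l\le l_0$, cover $P$. Together with finitely many balls of $\mathcal O$, they cover $\bar B_1(q)$.

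Averages over converging balls converge. Hence, for large $i$, the ball $\bar B_1(p_i)$ is covered by finitely many balls with $\sum r^k\le1/4$ and by the sets
\[
V_l^i:=\{x\in B_l^i:\ (A_{u_i^l})_\rho(x)>2I\},\qquad l\le l_0 .
\]
By Lemma \ref{lem:trace}(i) and the choice of $\rho$, the set
\[
F_l:=\Sigma^k\cap\bar B_1(p_i)\cap V_l^i\cap\{M_kg_i\le\Lambda'\}
\]
satisfies \eqref{eq:good} for the map $u_i^l$, with constants independent of $i$. We conclude by applying Proposition \ref{prop:chart} to each $F_l$ and setting $F:=\bigcup_{l\le l_0}F_l$. \qed

\subsection{Proof of Theorem \ref{th:volume}}
We shall use Allard's strong constancy lemma \cite{All86} in the following form. Let $\nu_i\ge0$ be measures on an open ball of $\R^k$ that converge weakly to $c\Leb^k$. Suppose that $|\int\nabla\psi\d\nu_i|\le\eps_i\|\nabla\psi\|_\infty$ for all $\psi\in C_c^\infty$, with $\eps_i\to0$. Then $\nu_i\to c\Leb^k$ in total variation on compact subsets.

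By \eqref{eq:SSigma} and Theorem \ref{th:rect}, every $\RCD(K,N)$ space of essential dimension at most $k$ satisfies
\begin{equation}\label{eq:upper}
\haus^k(B_r(x))\le Cr^k\qquad\text{for }r\le1 .
\end{equation}

\textbf{Step 1.} Suppose that the $X_i$ are normalized $\RCD(K_i,N)$ spaces of essential dimension at most $k$, with $K_i\to0$, and that $X=\R^k$. We claim that $\haus^k(B_1(p_i))\to\omega_k$, the volume of the Euclidean unit ball.

Let $u_i:B_8(p_i)\to\R^k$ be harmonic approximations of the identity. Then $A_{u_i}\to I$ in $L^1$. By \eqref{eq:hessian}, $g_i:=\chi_{B_4(p_i)}|\nabla A_{u_i}|^2$ has integral at most $\delta_i^2$, for some positive $\delta_i\to0$. Put $G_i:=B_2(p_i)\cap\{M_kg_i\le\delta_i\}$. By Lemma \ref{lem:maximal} and \eqref{eq:upper},
\begin{equation}\label{eq:bad}
(\haus^k+\mm_i)\big(B_2(p_i)\setminus G_i\big)\to0 .
\end{equation}
By Lemma \ref{lem:trace}(i), $\fint_{B_t(x)}|A_{u_i}-I|\d\mm_i\to0$ uniformly in $x\in G_i$ and $t\le1/2$.

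It follows that $u_i$ is $(1+o(1))$-bi-Lipschitz on $G_i$. Indeed, take distinct $x_i,y_i\in G_i$ and set $t_i:=\sfd_i(x_i,y_i)$. If $t_i$ stays away from $0$, then $|u_i(x_i)-u_i(y_i)|/t_i\to1$ by uniform convergence. If $t_i\to0$, we rescale by $1/t_i$ and apply Proposition \ref{prop:stability}(ii) with $A=I$. The factor $Z$ is a point by Theorem \ref{th:known}(ii), and we reach the same conclusion. Therefore
\[
\haus^k(B_1(p_i))=\Leb^k(E_i)+o(1),\qquad E_i:=u_i(G_i\cap B_1(p_i)).
\]
Uniform convergence gives $\limsup_i\Leb^k(E_i)\le\omega_k$.

For the lower bound, let $\nu_i$ be the image under $u_i$ of the restriction of $\mm_i$ to $B_2(p_i)$. Then $\nu_i\to\Leb^k/\omega_k$ weakly in $B_{3/2}(0)$. For large $i$ and any $\psi\in C_c^\infty(B_{3/2}(0))$, the function $\psi\circ u_i$ has compact support in $B_2(p_i)$. Testing the harmonicity of $u_i$ with it gives $\int A_{u_i}(\nabla\psi\circ u_i)\d\mm_i=0$, so that
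\[
\Big|\int\nabla\psi\d\nu_i\Big|\le\|\nabla\psi\|_\infty\int_{B_2(p_i)}|A_{u_i}-I|\d\mm_i .
\]
Let $\lambda<1$. For large $i$, every point of $B_2(p_i)$ that is mapped into $B_\lambda(0)\setminus E_i$ lies outside $G_i$. So $\nu_i(B_\lambda(0)\setminus E_i)\to0$ by \eqref{eq:bad}. By Allard's lemma, $\Leb^k(B_\lambda(0)\setminus E_i)\to0$ as well. This proves the claim.

\textbf{Step 2.} In the general case, $X$ has essential dimension at most $k$ by Theorem \ref{th:known}(ii). By \eqref{eq:upper}, the measures $\haus^k$ on $X_i$ are locally uniformly bounded. Let $\nu$ be the weak limit of a subsequence. Then $\nu(B_r(x))\le Cr^k$ for $r\le1$, so $\nu\ll\haus^k$. By Theorem \ref{th:dim}, $\haus^k(\Sigma^{k-1})=0$. Thus both $\nu$ and $\haus^k$ are concentrated on $\cR_k=X\setminus\Sigma^{k-1}$.

Let $x\in\cR_k$. Step 1 applied to the spaces $X_{x,r}$ shows that $\haus^k(B_r(x))/r^k\to\omega_k$ as $r\to0$. Step 1 applied to diagonal sequences of rescalings of the $X_i$ shows that $\nu(B_r(x))/r^k\to\omega_k$. This is first obtained along radii for which the sphere is $\nu$-negligible, and then for all radii by monotonicity. Hence the two measures are asymptotically doubling and have ratio tending to $1$ at every point of $\cR_k$. By the differentiation theorem \cite[2.8.17, 2.9.7]{Fed69}, $\nu=\haus^k$. \qed

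\section{Sharpness of the thresholds}\label{sec:examples}

We conclude by showing that neither Theorem \ref{th:dim} nor Theorem \ref{th:rect} extends beyond the stated range.

\begin{theorem}\label{th:examples}
Let $k\ge1$ be an integer.
\begin{itemize}
\item[(i)] For every real $N>k+2$ there is an $\RCD(0,N)$ space of essential dimension $k+1$ with $\dim_H\cS^k>k$.
\item[(ii)] For $N=k+2$ there is a limit of complete $N$-manifolds with a uniform lower Ricci bound, of essential dimension $k+1$, such that $\haus^k$ is not $\sigma$-finite on $\cS^k$. In particular $\cS^k$ is not $k$-rectifiable.
\end{itemize}
\end{theorem}

The spaces in (i) are the Grushin half-spaces of \cite{PW22,DHPW23}, and we only keep track of the parameters. Part (ii) shows that the rectifiability theorem of \cite{CJN21} fails under collapse, already for the top stratum. It uses a collapsing neck with a very long core. Related mechanisms appear in the recent counterexamples to Yau's scalar curvature question \cite{HZ26,Xu26,Che26}.

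\begin{proof}[Proof of Theorem \ref{th:examples}(i)]
Let $\beta>0$ and $a:=1+k\beta$. On $(0,\infty)\times\R^k$ consider
\[
g={\rm d}r^2+r^{-2\beta}|{\rm d}y|^2,\qquad\mm=r^a\vol_g .
\]
The $N$-dimensional Bakry--\'Emery Ricci tensor is diagonal. In the $y$-directions its eigenvalue is $\beta(a-1-k\beta)r^{-2}=0$. In the direction $\partial_r$ it is
\[
\Big(a-\frac{a^2}{N-k-1}-k\beta(1+\beta)\Big)r^{-2}.
\]
This is positive for small $\beta$, because $N-k-1>1$.

The retraction $r\mapsto\max\{r,\delta\}$ is $1$-Lipschitz. So the sets $\{r\ge\delta\}$ are convex, and hence are $\RCD(0,N)$ spaces \cite{Han20}. As $\delta\to0$ they converge to the metric completion $X=[0,\infty)\times\R^k$, which is therefore $\RCD(0,N)$.

The maps $(r,y)\mapsto(\lambda r,\lambda^{1+\beta}y)$ multiply distances by $\lambda$, and Euclidean motions in $y$ are isometries. Thus the distance on $\{r=0\}$ is a constant multiple of $|y-y'|^{1/(1+\beta)}$, and this set has dimension $k(1+\beta)$. The tangent cone at each of its points is $X$ itself. Since $X$ has essential dimension $k+1$ and is not flat, it does not split $\R^{k+1}$.
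\end{proof}

\begin{proof}[Proof of Theorem \ref{th:examples}(ii)]
We first treat $k=1$. The metric ${\rm d}r^2+h(r)^2{\rm d}y^2+f(r)^2{\rm d}\varphi^2$, with $y\in\R$ and $\varphi\in\mathbb S^1$, has Ricci eigenvalues
\begin{equation}\label{eq:ricci}
-\frac{h''}h-\frac{f''}f,\qquad-\frac{(fh')'}{fh},\qquad-\frac{(hf')'}{fh}.
\end{equation}
They do not change when $f$ is multiplied by a constant. Write $\ell:=\log(1/r)$. Choose smooth positive functions $h,f$ on $(0,\infty)$, constant for $r\ge1$, such that
\[
h=\sqrt\ell,\qquad f=r\sqrt\ell\qquad\text{for }r\le e^{-2}.
\]
In this range $fh'=-1/2$ and $hf'=\ell-1/2$, and the eigenvalues \eqref{eq:ricci} are
\[
\frac1{2r^2\ell^2},\qquad0,\qquad\frac1{r^2\ell}.
\]
Hence they are bounded from below on $(0,\infty)$.

For $\delta<e^{-2}$ define $\eps$ by $\eps f'(\delta)=1/2$, so that $\eps\to0$ as $\delta\to0$. On $[\delta,\infty)$ we use the warping functions $h$ and $\eps f$. We extend them in a $C^1$ way to $[\delta',\delta]$, where $\delta-\delta'=\frac32\eps f(\delta)\le\delta$.

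The extension of $\eps f$ is chosen smooth, concave, increasing, and equal to $r-\delta'$ near $\delta'$. This is possible because its mean slope $2/3$ lies between $1/2$ and $1$. The extension of $h$ is chosen smooth, concave, nonincreasing, and constant near $\delta'$. With these signs the three quantities in \eqref{eq:ricci} are nonnegative, and the metric closes up smoothly at $r=\delta'$. The expressions \eqref{eq:ricci} are affine in the second derivatives, so mollifying near $r=\delta$ lowers them by an arbitrarily small amount. We obtain complete metrics on $\R^3$ with a lower Ricci bound independent of $\delta$.

Let $X=[0,\infty)\times\R$ be the completion of ${\rm d}r^2+h^2{\rm d}y^2$. As before, the sets $\{r\ge\delta\}$ are convex in $X$. Before mollification, the map $(r,y,\varphi)\mapsto(\max\{r,\delta\},y)$ is $1$-Lipschitz, has an isometric section, and has fibres of diameter $O(\eps+\delta)$. So our manifolds converge to $X$ as $\delta\to0$.

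As $t\to0$ we have $h(tr)/h(t)\to1$, locally uniformly in $r\in(0,\infty)$. Thus the tangent cone at every point of $\partial X:=\{r=0\}$ is isometric to a flat half-plane. Suppose that two points $(0,y)$ and $(0,y')$ are at distance at most $t<e^{-2}$. A geodesic between them stays in $\{r\le t\}$, where $h\ge h(t)$. Hence
\begin{equation}\label{eq:snow}
|y-y'|\le\frac{t}{\sqrt{\log(1/t)}} .
\end{equation}

For general $k$ take $X\times\R^{k-1}$, which is a limit of $(k+2)$-manifolds. Its stratum $\cS^k$ is $\partial X\times\R^{k-1}$, which we identify with $\R^k$ through the coordinates. By \eqref{eq:snow}, a subset of $\cS^k$ of small diameter $t$ has Lebesgue outer measure at most $t^k/\sqrt{\log(1/t)}$. So every subset of finite $\haus^k$ measure is Lebesgue negligible, and countably many of them cannot cover $\cS^k$.
\end{proof}

\end{document}
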